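\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage{parskip}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{qn}{Question}

\begin{document}
\title{On rank gradient, group laws and dense free subgroups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove Nikolov's conjecture that an infinite finitely generated residually finite group satisfying a law has rank gradient zero. In fact such a group has fixed price one, and a coset identity may replace the law. We also show that every profinite completion of a $d$-generated group with positive rank gradient contains a dense free subgroup of rank $d+1$.
\end{abstract}

\section{Introduction}

Let $\Gamma$ be an infinite finitely generated residually finite group, and write $d(\Gamma)$ for the least size of a generating set. By a \emph{chain} in $\Gamma$ we mean a descending sequence $(\Gamma_i)$ of normal subgroups of finite index with trivial intersection. Its rank gradient, introduced by Lackenby \cite{L2}, is
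\[ RG(\Gamma,(\Gamma_i))=\lim_{i\to\infty}\frac{d(\Gamma_i)-1}{|\Gamma:\Gamma_i|}. \]
For a finitely generated profinite group $G$ one uses open subgroups and topological generators. The limit is then independent of the chain and is written $RG(G)$.

Positive rank gradient is a weak form of freeness. It rules out amenability \cite{AJN}, and for finitely presented groups its mod $p$ analogue implies largeness \cite{L}. It does not produce a free subgroup of $\Gamma$, as the torsion groups of Osin \cite{O} and Schlage-Puchta \cite{SP} show. Nikolov \cite{N} proved that a profinite group with positive rank gradient satisfies no law, and that a pro-$p$ group with positive rank gradient has a dense non-abelian free subgroup. He conjectured that the first statement holds for abstract residually finite groups, and proved a version of this in which $d(\Gamma_i)$ is replaced by the rank of the abelianization. The difficulty is that $\Gamma_i$ may need many more generators than its finite images do.

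We prove the conjecture, for every chain and under a weaker hypothesis. A \emph{coset identity} of $\Gamma$ is a nontrivial element $w$ of a free group $F_k$ which vanishes on $g_1\Delta\times\cdots\times g_k\Delta$, for some $g_1,\ldots,g_k \in \Gamma$ and some normal subgroup $\Delta$ of finite index. Laws are the case $\Delta=\Gamma$.

\begin{thm}\label{main}
Let $\Gamma$ be an infinite finitely generated residually finite group which satisfies a law, or more generally a coset identity. Then $RG(\Gamma,(\Gamma_i))=0$ for every chain $(\Gamma_i)$.
\end{thm}

The conjecture was motivated by a question of A.~Thom, recorded in \cite{N}.

\begin{qn}[A. Thom]\label{thom}
Does the profinite completion of every non-amenable residually finite group contain a non-abelian free subgroup?
\end{qn}

We do not settle Question \ref{thom} in general. We answer it, in a strong form, for groups of positive rank gradient.

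\begin{thm}\label{dense}
Let $\Gamma$ be a $d$-generated group with positive rank gradient along some chain. Then every profinite group containing $\Gamma$ as a dense subgroup has a dense free subgroup of rank $d+1$.

In particular, a finitely generated profinite group $G$ with $RG(G)>0$ has a dense free subgroup of rank $d(G)+1$.
\end{thm}

The last sentence answers Question 2 of \cite{N}, which asks for any non-abelian free subgroup of $G$.

Both theorems come from a result about cost. A countable group has \emph{fixed price one} if all its free probability measure preserving actions have cost one \cite{G}. Ab\'ert and Nikolov \cite[Theorem 1]{AN} proved that $1+RG(\Gamma,(\Gamma_i))$ is the cost of the action of $\Gamma$ on $\varprojlim\Gamma/\Gamma_i$. So rank gradient concerns one particular action. It is not enough to find some other action of cost one, since different free actions of a group can have different costs \cite{OAI}.

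Say that $\Gamma$ has \emph{large amenable subgroups} if it has an infinite amenable subgroup, or finite subgroups of arbitrarily large order. Every group of infinite exponent has this property.

\begin{thm}\label{price}
Let $\Gamma$ be a countable group with large amenable subgroups. If $\Gamma$ satisfies a coset identity then $\Gamma$ has fixed price one. This applies to every countably infinite residually finite group with a coset identity.
\end{thm}

For Theorem \ref{dense} we have to allow constants in the identities. The main technical result is the following.

\begin{thm}\label{mixed}
Let $\Gamma$ be a countable group with large amenable subgroups which does not have fixed price one. Then the largest amenable normal subgroup $K$ of $\Gamma$ is finite. Let
\[ w=c_0y_1c_1\cdots y_\ell c_\ell,\qquad \ell\geq1,\quad c_j\in\Gamma,\quad y_j\in\{x_1^{\pm1},\ldots,x_k^{\pm1}\}, \]
and assume that $c_j\notin K$ whenever $1\leq j<\ell$ and $y_{j+1}=y_j^{-1}$. Then for every normal subgroup $\Delta$ of finite index and all $g_1,\ldots,g_k\in\Gamma$ there are $t_i\in g_i\Delta$ with $w(t_1,\ldots,t_k)\neq1$.
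\end{thm}

\begin{cor}\label{mif}
Let $\Gamma$ be a finitely generated group with positive rank gradient along some chain and with no nontrivial finite normal subgroup.

1. If $\Gamma$ is dense in a profinite group $G$, then the map $\Gamma*F_k\to G$ defined by $(t_1,\ldots,t_k)\in G^k$ is injective for a comeagre set of tuples. Moreover $\Gamma$ satisfies no nontrivial identity with constants.

2. The reduced $C^*$-algebra of $\Gamma$ is simple.
\end{cor}

The absence of identities with constants was known for acylindrically hyperbolic groups \cite{HO}, and part 2 for groups with a non-zero $\ell^2$-Betti number \cite{BKKO}, in both cases assuming there is no nontrivial finite normal subgroup.

The closest earlier work on cost is that of Donoso-Echenique and Silva \cite{DS}. They prove that free Burnside groups of large odd exponent have a free action of cost one. They start from an infinite subgroup and connect its cosets by sparse random edges, using disjoint cycles which come from the relations $(ab)^n=1$ and from finiteness of centralizers. Random sprinkling of this kind is standard in percolation, see \cite{HP}. Enlarging a subgroup at no cost is the idea behind weak normality, see \cite{G} and \cite{PT}. We apply these ideas to an arbitrary action, and enlarge a subgroup until short paths between its cosets become scarce. The resulting graph is fine in the sense of Bowditch \cite{B}. We then use an argument with large angles, familiar from relative hyperbolicity, although our graph need not be hyperbolic.

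Theorem \ref{price} leaves out the odd exponent Burnside groups of \cite{DS}, and we do not decide whether they have fixed price one.

\section{Proofs}

In Sections \ref{rel}--\ref{pmixed}, $\Gamma$ is a countably infinite group with a free measure preserving action on a standard probability space $(X,\mu)$. We write the action on the right and ignore null sets.

\subsection{Relative cost}\label{rel}

A \emph{graphing} $\Phi$ is a countable family of pairs $(A,\gamma)$ with $A\subseteq X$ Borel and $\gamma\in\Gamma$. Such a pair joins $x$ to $x\gamma$ for all $x\in A$. The cost of $\Phi$ is the sum of the measures $\mu(A)$.

Let $H\leq\Gamma$ and $T\subseteq\Gamma$. Consider the graphings $\Phi$ such that, for almost all $x$ and all $g\in T$, the points $x$ and $xg$ are equivalent under the relation generated by $\Phi$ and the $H$-orbits. Let $r(T|H)$ be the infimum of their costs. We stress that $\Phi$ may use elements outside $\langle H,T\rangle$. Put $c(H)=r(H|\{1\})$. Then $c(\Gamma)$ is the cost of the action, and $c(\Gamma)\geq1$ by \cite{G}. Taking unions of graphings gives
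\begin{equation}\label{sub}
r(\langle H,T\rangle|H)\leq\sum_{g\in T}r(g|H),\qquad r(T|H_0)\leq r(T|H)+r(H|H_0).
\end{equation}
If $H$ is amenable then its orbit relation is hyperfinite \cite{OW}, and so $c(H)\leq1$.

Let $S=(s_1,\ldots,s_k)$ be a family of elements of $\Gamma\setminus H$. The graph $Y(H,S)$ has vertex set $\Gamma/H$. For every $\gamma\in\Gamma$ and $1\leq i\leq k$ it has an edge $(\gamma,i)$ from $\gamma H$ to $\gamma s_iH$. It may have multiple edges but has no loops. The group $\Gamma$ acts on it from the left, transitively on vertices. Paths may cross edges in either direction.

\begin{lemma}\label{sprinkle}
Suppose that $H$ and $gH\neq H$ are joined in $Y(H,S)$ by $N$ edge-disjoint paths of length at most $m$. Then for every $0<\delta<1$
\[ r(g|H)\leq k\delta+(1-\delta^m)^N. \]
\end{lemma}

\textbf{Proof:} Let $T$ be the finite set of all $\gamma$ such that some edge $(\gamma,i)$ lies on one of the paths. A Borel graph of bounded degree has a finite Borel colouring \cite{KST}. As the action is free, we can therefore partition $X$ into finitely many Borel sets so that, for each $x$, the points $x\gamma$ with $\gamma\in T$ lie in different parts. Form random sets $A_1,\ldots,A_k$ by including each part in each $A_i$ with probability $\delta$, all choices being independent.

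Call an edge $(\gamma,i)$ \emph{open at $x$} if $x\gamma\in A_i$. For fixed $x$ the edges on our paths are open independently, each with probability $\delta$. Let $D$ be the set of $x$ at which none of the $N$ paths is entirely open. By Fubini's theorem the expected measure of $D$ is at most $(1-\delta^m)^N$.

Take the graphing $(A_1,s_1),\ldots,(A_k,s_k),(D,g)$. An edge $(\gamma,i)$ which is open at $x$ links the $H$-orbits $x\gamma H$ and $x\gamma s_iH$. So for $x\notin D$ an open path links $xH$ to $xgH$, while for $x\in D$ the points $x$ and $xg$ are joined directly. The expected cost of this graphing is at most $k\delta+(1-\delta^m)^N$. $\square$

\subsection{Short paths}

A path is \emph{simple} if it repeats no vertex.

\begin{lemma}\label{count}
Let $Y$ be a graph without loops and let $m,N\geq1$.

1. Suppose that no two distinct vertices are joined by $N$ edge-disjoint paths of length at most $m$. Then any two vertices are joined by at most $p(m,N)$ simple paths of length at most $m$, where $p(m,N)$ does not depend on $Y$.

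2. Suppose that no two distinct vertices are joined by infinitely many edge-disjoint paths of length at most $m$. Then any two vertices are joined by only finitely many simple paths of length at most $m$.
\end{lemma}

\textbf{Proof:} We bound the number of simple paths of length at most $n\leq m$ from $u$ to $v$ by induction on $n$. If $n=0$ or $u=v$ there is at most one. Otherwise choose a maximal edge-disjoint family of such paths, and let $E$ be the set of its edges. Then $|E|\leq nN$ in part 1, and $E$ is finite in part 2.

By maximality every path under consideration crosses an edge of $E$. Removing that edge leaves two simple paths of length at most $n-1$. Their endpoints are determined by $u$, $v$, the edge and its direction. Part 2 follows, and so does part 1 with $p(0,N)=1$ and $p(n,N)=2nN\,p(n-1,N)^2$. $\square$

We translate this into a statement about words. A subset $B\subseteq H$ is \emph{exceptional} for $(H,S,m)$ if
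\begin{equation}\label{word}
\sigma_1h_1\sigma_2\cdots h_{n-1}\sigma_n\notin H
\end{equation}
whenever $1\leq n\leq m$, each $\sigma_j$ is one of $s_1^{\pm1},\ldots,s_k^{\pm1}$, and each $h_j\in H\setminus B$. We call the $\sigma_j$ the \emph{letters} and the $h_j$ the \emph{corners} of the word.

\begin{lemma}\label{angles}
Suppose that for each letter $\sigma$ there are at most $p$ simple paths of length at most $m$ from $H$ to $\sigma^{-1}H$ in $Y(H,S)$. Then $(H,S,m)$ has an exceptional set with at most $2kp$ elements.
\end{lemma}

\textbf{Proof:} Regard $s_1^{\pm1},\ldots,s_k^{\pm1}$ as $2k$ distinct symbols. The directed edges of $Y(H,S)$ correspond bijectively to the pairs $[\gamma,\sigma]$ with $\gamma\in\Gamma$ and $\sigma$ a letter, where $[\gamma,\sigma]$ runs from $\gamma H$ to $\gamma\sigma H$. Each path in the hypothesis begins with an edge $[h,\sigma']$ for a unique $h\in H$. Let $B$ consist of these elements $h$, so that $|B|\leq2kp$.

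Suppose that a word as in (\ref{word}) lies in $H$. Put $h_n=1$, $\gamma_0=1$, $\gamma_j=\gamma_{j-1}\sigma_jh_j$ and $v_j=\gamma_jH$. The edge $[\gamma_{j-1},\sigma_j]$ runs from $v_{j-1}$ to $v_j$, and $v_n=v_0$. Choose $i<j$ with $v_i=v_j$ and $j-i$ minimal. There are no loops, so $j\geq i+2$. By minimality the part of our walk from $v_{i+1}$ to $v_j=v_i$ is a simple path.

Translate this path by $(\gamma_i\sigma_{i+1})^{-1}$. We obtain a simple path from $H$ to $\sigma_{i+1}^{-1}H$ with first edge $[h_{i+1},\sigma_{i+2}]$. Hence the corner $h_{i+1}$ lies in $B$, a contradiction. $\square$

\subsection{Separated subgroups}

Let $m\geq2$ and $q\geq1$. A proper subgroup $H<\Gamma$ is \emph{$(m,q)$-separated} if, for every family $S$ of at most $m$ elements of $\Gamma\setminus H$, there is a finite exceptional set $B$ for $(H,S,m)$ with
\[ |H|>q(|B|+1)^2. \]
Conjugates of $(m,q)$-separated subgroups are $(m,q)$-separated. If $H$ is separated and $s\notin H$, then (\ref{word}) applied to $s^{-1}hs$ shows that
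\begin{equation}\label{mal}
H\cap sHs^{-1}\ \text{ is finite.}
\end{equation}
In particular $H$ has infinite index and its normal core is finite.

\begin{prop}\label{exist}
Suppose that $c(\Gamma)>1$ and that $\Gamma$ has large amenable subgroups. Then for all $m$ and $q$ there is an $(m,q)$-separated subgroup. It can be chosen to contain any given infinite amenable subgroup.
\end{prop}

\textbf{Proof:} We distinguish two cases.

\emph{Case 1: some infinite subgroup $H_0$ has $c(H_0)<c(\Gamma)$.} Any infinite amenable subgroup can serve as $H_0$. Define
\[ H=\{g\in\Gamma\ |\ r(g|H_0)=0\}. \]
By (\ref{sub}) this is a subgroup containing $H_0$, and $r(H|H_0)=0$. Again by (\ref{sub}), we have $c(H)\leq c(H_0)$, so $H\neq\Gamma$, and $r(g|H)>0$ for every $g\notin H$.

Let $S$ be a finite family outside $H$. Suppose that two distinct vertices of $Y(H,S)$ are joined by infinitely many edge-disjoint paths of length at most $m$. After translating, these vertices are $H$ and $gH$ with $g\notin H$. Letting $N\to\infty$ and then $\delta\to0$ in Lemma \ref{sprinkle} gives $r(g|H)=0$, which is false. So Lemmas \ref{count} and \ref{angles} provide a finite exceptional set. Since $H$ is infinite, it is $(m,q)$-separated.

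\emph{Case 2: every infinite subgroup $H_0$ has $c(H_0)\geq c(\Gamma)$.} Then all amenable subgroups are finite. In particular there is no infinite strictly ascending sequence of finite subgroups. So every finite subgroup lies in a maximal one, and by hypothesis there are maximal finite subgroups $H$ of arbitrarily large order.

Let $H$ be any of them and let $g\notin H$. The group $\langle H,g\rangle$ is infinite, so
\[ c(\Gamma)\leq c(\langle H,g\rangle)\leq1+r(g|H). \]
Thus $r(g|H)\geq\eta$, where $\eta=\min\{1,c(\Gamma)-1\}>0$. Fix $\delta$ and $N$ with $m\delta+(1-\delta^m)^N<\eta$. They do not depend on $H$.

Let $S$ be a family of at most $m$ elements outside $H$. By Lemma \ref{sprinkle}, no two distinct vertices of $Y(H,S)$ are joined by $N$ edge-disjoint paths of length at most $m$. Lemmas \ref{count} and \ref{angles} give an exceptional set of size at most $2m\,p(m,N)$. This bound is independent of $H$ and $S$, so $H$ is $(m,q)$-separated once $|H|$ is large enough. $\square$

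\subsection{Proof of Theorem \ref{mixed}}\label{pmixed}

Fix a free action with $c(\Gamma)>1$. If $K$ were infinite, Proposition \ref{exist} would place it inside a separated subgroup $H$. Since $K$ is normal this contradicts (\ref{mal}). So $K$ is finite, and it contains every finite normal subgroup.

We first move a separated subgroup away from the constants.

\begin{lemma}\label{avoid}
Let $C\subseteq\Gamma\setminus K$ be finite and let $H$ be $(m,q)$-separated, where $m\geq\max\{3,|C|\}$ and $q\geq2$. Then some conjugate of $H$ is disjoint from $C$.
\end{lemma}

\textbf{Proof:} Replace $H$ by a conjugate for which $|C\cap H|$ is least, and suppose that $c\in C\cap H$. The core of $H$ is finite, hence contained in $K$. So there is $s\in\Gamma$ with $s^{-1}cs\notin H$, and necessarily $s\notin H$. Let $S$ consist of $s$ and the elements of $C\setminus H$. Let $B$ be an exceptional set as in the definition of separation, and put $b=|B|$.

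We claim that there is $a\in H$ with $a,a^{-1}\notin B$ such that either $a$ commutes with $c$, or $a^{-1}ca\notin B$. If $|C_H(c)|>2b$ we can take $a\in C_H(c)$. Otherwise at most $2b^2$ elements $a\in H$ satisfy $a^{-1}ca\in B$, and the claim follows from $|H|>2b^2+2b$.

In both cases $s^{-1}(a^{-1}ca)s\notin H$: by the choice of $s$ in the first, and by (\ref{word}) in the second. For $c'\in C\setminus H$ the word $s^{-1}a^{-1}c'as$ has three letters and corners $a^{-1},a$, so it too lies outside $H$. Thus $(as)H(as)^{-1}$ contains neither $c$ nor any element of $C\setminus H$. This contradicts the minimality of $|C\cap H|$. $\square$

Now let $w$, $\Delta$ and $g_1,\ldots,g_k$ be as in the theorem. Conjugating $w$, we may assume that $c_0=1$. Put
\[ m=k+2\ell,\qquad q=(2+4k\ell)\,|\Gamma:\Delta|. \]
By Proposition \ref{exist} and Lemma \ref{avoid} there is an $(m,q)$-separated subgroup $H$ such that
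\begin{equation}\label{const}
c_j\in H\ \Longrightarrow\ c_j\in K \qquad (1\leq j\leq\ell).
\end{equation}
As $H$ has infinite index, we can choose $s_i\in g_i\Delta\setminus H$ for each $i$. Let $S$ consist of $s_1,\ldots,s_k$ and those $c_j$ which lie outside $H$. Let $B$ be an exceptional set for $(H,S,m)$ as in the definition of separation. Then $|H\cap\Delta|>(2+4k\ell)|B|$.

For each of the $2k$ symbols $y\in\{x_1^{\pm1},\ldots,x_k^{\pm1}\}$ we choose an element $a(y)\in H\cap\Delta$, subject to

(i) $a(y)\notin B$ and $a(y)^{-1}\notin B$;

(ii) $a(y)^{-1}c_j\,a(y')\notin B$ whenever $y\neq y'$ and $1\leq j\leq\ell$.

The elements can be chosen one at a time. At each step (i) excludes at most $2|B|$ values and (ii) excludes at most $4k\ell|B|$. Define
\[ t_i=a(x_i)\,s_i\,a(x_i^{-1})^{-1}. \]
Then $t_i\in g_i\Delta$, because $\Delta$ is normal. Write $s(x_i^{\pm1})=s_i^{\pm1}$. Under the substitution $x_i\mapsto t_i$ each symbol $y$ takes the value $a(y)s(y)a(y^{-1})^{-1}$. In $w(t_1,\ldots,t_k)$ the factor between the letters $s(y_j)$ and $s(y_{j+1})$ is therefore
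\[ a(y_j^{-1})^{-1}\,c_j\,a(y_{j+1}). \]
If $c_j\notin H$, we regard $c_j$ as a letter. By (i) the corners on either side of it lie in $H\setminus B$. If $c_j\in H$, then $c_j\in K$ by (\ref{const}), and so $y_{j+1}\neq y_j^{-1}$ by the assumption on $w$. By (ii) the whole factor is then a single corner in $H\setminus B$.

The initial factor $a(y_1)$ lies in $H$. The final factor $a(y_\ell^{-1})^{-1}c_\ell$ either lies in $H$, or is a corner in $H\setminus B$ followed by the letter $c_\ell$. Hence $w(t_1,\ldots,t_k)\in HuH$, where $u$ is a word as in (\ref{word}) with at most $2\ell$ letters. It follows that $w(t_1,\ldots,t_k)\notin H$, and in particular $w(t_1,\ldots,t_k)\neq1$. $\square$

\subsection{Proofs of Theorems \ref{main} and \ref{price}}

A nontrivial reduced word without constants satisfies the hypothesis of Theorem \ref{mixed}, since $y_{j+1}=y_j^{-1}$ never occurs. This proves the first assertion of Theorem \ref{price}.

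Let $\Gamma$ be countably infinite and residually finite. If its exponent is infinite, it has large cyclic subgroups. If its exponent is finite, it is locally finite by the solution of the restricted Burnside problem \cite{HH,Z1,Z2}, and so is itself amenable. In both cases $\Gamma$ has large amenable subgroups, which completes the proof of Theorem \ref{price}.

For a chain $(\Gamma_i)$, the action of $\Gamma$ on $\varprojlim\Gamma/\Gamma_i$ is free and preserves Haar measure. By \cite[Theorem 1]{AN} its cost is $1+RG(\Gamma,(\Gamma_i))$. Theorem \ref{main} follows. $\square$

The same two facts show that Theorem \ref{mixed} applies to every finitely generated group with positive rank gradient along some chain. We use this below.

\subsection{Proof of Theorem \ref{dense}}

Let $\Gamma$ be dense in the profinite group $G$, and let $K$ be as in Theorem \ref{mixed}. Choose generators $g_1,\ldots,g_d$ of $\Gamma$. At least one of them lies outside $K$. Multiplying by it those that lie in $K$, we may assume that $g_i\notin K$ for all $i$.

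Let $F$ be the free group on $x_1,\ldots,x_d,z$, and identify $\mathrm{Hom}(F,G)$ with $G^{d+1}$. Let $\Sigma$ be the set of homomorphisms $\psi\circ\alpha$, where $\alpha\in\mathrm{Aut}(F)$ and $\psi:F\to\Gamma$ satisfies $\psi(x_i)=g_i$ for all $i$. Let $\Omega$ be the closure of $\Sigma$ in $G^{d+1}$. Every element of $\Sigma$ maps onto $\Gamma$, so every element of $\Omega$ has dense image in $G$.

For $1\neq w\in F$ the set $\{\phi\in\Omega\ |\ \phi(w)=1\}$ is closed. We show that it has empty interior in $\Omega$. The Baire category theorem then gives an injective $\phi\in\Omega$, whose image is the required subgroup. The use of Baire category here follows L\'evai and Pyber, see \cite{N}.

Let $\phi\in\Sigma$ and let $U$ be an open normal subgroup of $G$. We need $\phi'\in\Sigma$ which agrees with $\phi$ modulo $U$ and has $\phi'(w)\neq1$. Composition with an automorphism of $F$ preserves $\Sigma$ and congruence modulo $U$. So, after changing $w$ by an automorphism, we may assume that $\phi(x_i)=g_i$ for all $i$. Write
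\[ w=z^{e_0}y_1z^{e_1}\cdots y_\ell z^{e_\ell},\qquad y_j\in\{x_1^{\pm1},\ldots,x_d^{\pm1}\}, \]
in reduced form. Thus $e_j\neq0$ whenever $y_{j+1}=y_j^{-1}$.

For each of the $2d$ symbols $y$ choose a multiple $n(y)$ of $|G:U|$, in such a way that $|n(y)-n(y')|>\max_j|e_j|$ for $y\neq y'$. Let $\beta\in\mathrm{Aut}(F)$ fix $z$ and send $x_i$ to $z^{n(x_i)}x_iz^{-n(x_i^{-1})}$. Then
\[ \beta(w)=z^{f_0}y_1z^{f_1}\cdots y_\ell z^{f_\ell}, \]
where $f_j=e_j-n(y_j^{-1})+n(y_{j+1})\neq0$ for $1\leq j<\ell$.

Substitute $g_i$ for $x_i$ in $\beta(w)$, obtaining a word $v(z)$ with constants. If $z$ does not occur in $v$, then $v=g_i^{\pm1}\neq1$ for some $i$. Otherwise every constant that stands between two mutually inverse occurrences of $z$ is some $g_i^{\pm1}$, and so lies outside $K$. In this case Theorem \ref{mixed} applies. Either way there is $t\in\phi(z)(\Gamma\cap U)$ with $v(t)\neq1$.

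Let $\psi$ send $x_i$ to $g_i$ and $z$ to $t$, and put $\phi'=\psi\circ\beta\in\Sigma$. Since $t^{n(y)}\in U$ for all $y$, the maps $\phi'$ and $\phi$ agree modulo $U$. Also $\phi'(w)=v(t)\neq1$. This proves the first assertion.

Finally let $G$ be finitely generated with $RG(G)>0$. Take a dense subgroup $\Gamma$ with $d(G)$ generators and a chain $(G_i)$ of open normal subgroups. The group $\Gamma_i=\Gamma\cap G_i$ is dense in $G_i$ and has index $|G:G_i|$ in $\Gamma$. Hence $d(\Gamma_i)\geq d(G_i)$ and $RG(\Gamma,(\Gamma_i))\geq RG(G)>0$. The first assertion now applies. $\square$

\subsection{Proof of Corollary \ref{mif}}

Here $K=\{1\}$. So every element $w\in\Gamma*F_k$ outside $\Gamma$, written in reduced form, satisfies the hypothesis of Theorem \ref{mixed}. In particular it does not vanish on $\Gamma^k$. Its zero set in $G^k$ is closed. If that set had an interior point, it would contain $g_1U\times\cdots\times g_kU$ for some open normal subgroup $U$ and some $g_i\in\Gamma$. This contradicts Theorem \ref{mixed} with $\Delta=\Gamma\cap U$. Part 1 follows from the Baire category theorem.

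For part 2 we use Kennedy's criterion \cite{K}. The reduced $C^*$-algebra of $\Gamma$ is simple if and only if, for every amenable $A\leq\Gamma$ and every finite $C\subseteq\Gamma\setminus\{1\}$, some conjugate of $A$ is disjoint from $C$. For infinite $A$ this follows from Proposition \ref{exist} and Lemma \ref{avoid}.

Suppose that $A$ is finite and that all its conjugates meet $C$. Then $\Gamma$ is covered by the finitely many sets $\{g\ |\ g^{-1}cg=a\}$ with $c\in C$ and $a\in A$. Each of them is empty or a coset of the centralizer of $c$. By Neumann's lemma \cite{Ne}, some $c\in C$ has a finite conjugacy class. The elements with finite conjugacy class form an amenable normal subgroup, so $c\in K=\{1\}$, a contradiction. $\square$

\end{document}
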